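\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\head}[1]{\bigskip\noindent{\it #1}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf The second main theorem with truncation level one}
\centerline{\bf for varieties fibred in curves over abelian varieties}

\bigskip
Siu and Yeung [SY97, SY03] proved a second main theorem for entire curves in an abelian variety, with multiplicities truncated at a finite level. Noguchi, Winkelmann and Yamanoi [NWY02] treated semi-abelian varieties, and the level was lowered to one in [Y04a, NWY08]. These theorems are cases of a conjecture which goes back to Griffiths [G72] (see [NW14, \S4.10]). It predicts that a Zariski dense entire curve $f$ in a projective manifold $X$ satisfies
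$$
T(r,f,K_X+D)\le N_1(r,f,D)+\varepsilon T(r,f,H)\qquad ||\leqno(1)
$$
for every simple normal crossing divisor $D$, every ample $H$ and every $\varepsilon>0$. Guo, Hou and Xie [GHX26b] have just proved this for surfaces. In higher dimension it was known for arbitrary $D$, as far as we are aware, only when $X$ is generically finite over an abelian variety.

\medskip
In this note we prove (1), in every dimension and for every $D$, when $X$ is fibred in curves over a simple abelian variety (Theorem A). For entire curves of finite order the abelian variety may be arbitrary. Nothing is assumed about the genus of the fibres, their degenerations, or the positivity of $K_X+D$. We do not prove the conjecture for general $X$.

\medskip
The problem is one of moving targets. A meromorphic function $x$ is to be compared with targets that are algebraic functions of an entire curve $a$ in the abelian variety. Yamanoi's theorem on moving targets [Y04b] gives an inequality whose error is a multiple of the characteristic function of $a$. Here that error can be as large as the main term, and we have to remove it (Theorem B).

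\medskip
The proof runs as follows. We rescale the curve around a random point, at the scale on which $a$ looks linear. The limit is a random entire curve with a translation invariant law. The area lost in the limit is controlled by Ahlfors' theory. If the limit satisfies no differential equation, we use a jet differential. If it satisfies one, we linearize the equation and count the zeros of the Wronskian of the linearization. The main point is that the local exponents are integers, bounded below by the order of contact with the targets, and only rarely large. This comes from an auxiliary polynomial. Algebraic limits can violate the inequality, but those that do lie in countably many subvarieties, which we add to the targets.

\medskip
The use of the normal bundle of a differential equation goes back to McQuillan [M98]. Measured families of leaves and their linearized holonomy are used for surfaces in [GHX26a, GHX26b]. We need no result from these three papers.

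\head{Notations and Terminology.}
The symbols $T,m,N,N_1$ denote the characteristic function, the proximity function, and the counting function with and without multiplicities. The sign $||$ allows an exceptional set of radii of finite logarithmic measure. We normalize $dd^c\log|z|=\delta_0$. For a measure $\nu$ on $\C$ put $\nu[r]=\int_1^r\nu(|z|<t)\,dt/t$. The counting measure of a discrete set $S$ is $[S]$. The letter $C$ denotes constants.

\medskip
Let $A$ be an abelian variety. A {\it system of targets} consists of distinct algebraic functions $\alpha_1,\dots,\alpha_q$ on $A$, where $q\ge2$, forming a Galois stable set, and a reduced divisor $\Delta$ outside which they are finite and pairwise distinct. Let $e_k$ be the $k$-th elementary symmetric function of the $x-\alpha_i$. It is a rational function on $A\times\PP_1$.

\medskip
Let $(a,x)$ be a holomorphic curve in $A\times\PP_1$ which lies neither over $\Delta$ nor in a target nor in $\{x=\infty\}$. Let $S$ be the set of points outside $a^{-1}\Delta$ at which $x\in\{\alpha_1,\dots,\alpha_q,\infty\}$. Put
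$$
\kappa=\hbox{absolutely continuous part of }\ dd^c\,\tfrac12\log\sum_i|x-\alpha_i|^{-2},
\qquad \sigma=\kappa-[S].
$$
Thus $\kappa[r]$ is the characteristic function of $[(x-\alpha_1)^{-1}:\dots:(x-\alpha_q)^{-1}]$. For constant targets it is $(q-1)T(r,x)+O(1)$.

\head{Theorem A.} Let $X$ be a projective manifold of dimension $n\ge2$ with a surjective morphism $\pi$ onto an abelian variety $A$ of dimension $n-1$. Let $f:\C\to X$ have Zariski dense image. Assume that $A$ is simple or that $\pi\circ f$ has finite order. Then (1) holds for every simple normal crossing divisor $D$, every ample $H$ and every $\varepsilon>0$.

\head{Theorem B.} Let $\dim A\ge 1$ and let $(a,x):\C\to A\times\PP_1$ have Zariski dense image. Assume that $A$ is simple or that $a$ has finite order. Put $T(r)=T(r,a)+T(r,x)$. Then for every system of targets and every $\varepsilon>0$,
$$
\sigma[r]\le\varepsilon T(r)\qquad ||.
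$$

\medskip
We shall use two known theorems.

\medskip\noindent
(Y) [Y04a, NWY08]. Let $a$ be a Zariski dense entire curve in an abelian variety, $\Delta$ a reduced divisor, and $Z$ a subvariety of codimension at least two. Then
$$
T(r,a,\Delta)\le N_1(r,a,\Delta)+\varepsilon T(r,a),\qquad
m(r,a,Z)+N(r,a,Z)\le\varepsilon T(r,a)\qquad ||.
$$

\noindent
(D) [De11, \S2]. Let $Y$ be a projective manifold and $F$ a $\mathbf Q$-line bundle with $K_Y+F$ ample. Then $Y$ carries a nonzero Green--Griffiths jet differential with values in a positive multiple of $F$.

\medskip
We treat the rescaled limits first. Theorem B comes next, and Theorem A is deduced from it at the end.

\head{Stationary Curves.}
A random function or measure on $\C$ is {\it stationary} if its law is invariant under translations. The {\it intensity} $I(\nu)$ of a stationary measure is its expected mass per unit area. In the ergodic case $\nu[R]=(I(\nu)+o(1))\pi R^2/2$ almost surely, if $I(|\nu|)<\infty$.

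\head{Lemma 1.} Let $u\ge0$ be a stationary difference of subharmonic functions with $I(|dd^cu|)<\infty$. Then $I(dd^cu)=0$ on every invariant event.

\medskip\noindent
{\it Proof.} We may assume ergodicity. By Jensen's formula the nonnegative functions $u(Rz)/R^2$ are bounded in $L^1_{loc}$. Their Laplacians have locally bounded mass, so they form a relatively compact family in $L^1_{loc}$. By the ergodic theorem they tend to $0$ in measure. Hence their Laplacians tend to $0$. Q.E.D.

\medskip
On an ergodic space let $\deg\varphi$ be the intensity of the normalized spherical area of a stationary meromorphic function $\varphi$. The usual inequalities for $T(R,\varphi)$ show that the functions of finite degree form a differential field. Apply Lemma 1 to $\log(1+|\varphi|^{\pm2})$. It shows that the zeros and the poles of $\varphi\ne0$ both have intensity $\deg\varphi$.

\medskip
Fix a system of targets. A {\it stationary curve} will mean an ergodic stationary curve $(a,x)$ for which $\sigma$ is defined, with $a(z)=b+zv$, $v\neq0$ and $\deg x<\infty$. By ergodicity the algebraic relations among its derivatives are almost surely independent of the sample. So is the Zariski closure $B$ of the line $a$, which is a translate of an abelian subvariety. Applying (Y) to the line, and noting that a stationary set of intensity zero is empty, we get the following.

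\medskip\noindent
(2) Almost surely the line misses any given subvariety of codimension at least two in $B$, and meets any given reduced divisor of $B$ with multiplicity one.

\medskip
Put
$$
n_p=\max_i\ord_p(x-\alpha_i)-1_S(p).
$$
This number vanishes outside $S\cup a^{-1}\Delta$. It is bounded linearly in terms of the orders of the $e_k$, so $\sum|n_p|\delta_p$ has finite intensity. Lemma 1, applied to $\frac12\log\sum|x-\alpha_i|^{-2}+\frac1q\log|e_q|\ge0$, gives
$$
I(\sigma)=I\Big(\sum_p n_p\delta_p\Big).\leqno(3)
$$
We also record that for a germ $\xi$ at $p$ and $\iota\in\{0,1\}$,
$$
\ord_p\Big(\xi\,\frac{\partial e_k}{\partial x}\Big)\ge\ord_pe_k-\iota\ \hbox{ for all }k
\quad\Longrightarrow\quad
\ord_p\xi\ge\max_i\ord_p(x-\alpha_i)-\iota.\leqno(4)
$$
Indeed $\partial e_k/\partial x=(q-k+1)e_{k-1}$. Choose $k$ so that exactly $k-1$ of the $x-\alpha_i$ have less than the maximal order. Then $\ord_pe_k-\ord_pe_{k-1}$ is at least that maximal order.

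\head{Lemma 2.} Let $\beta$ be an ergodic stationary meromorphic function of finite degree, with simple poles and real residues $c_p$. Suppose that $\sum c_p^-\delta_p$ and $\sum(c_p^+)^\eta\delta_p$ have finite intensity, for some $0<\eta\le 1$. Then $I(\sum c_p\delta_p)\le0$.

\medskip\noindent
{\it Proof.} Suppose that the intensity is positive, possibly infinite, and fix a typical sample. The function $M(R)=\sum_{|p|\le R}|c_p|$ satisfies $R^2=O(M(R))$ and $M(R)=o(R^l)$ for some integer $l$. Write
$$
\beta=\sum_p\frac{c_p}{z-p}\Big(\frac zp\Big)^{l+1}+E(z)
$$
with $E$ entire, and let $\mathcal E(R)=\max_{|z|\le R}\log^+|E|$. The proximity function of the series is $O(\log R)$ and $T(R,\beta)=O(R^2)$. Hence $\mathcal E(R)=O(R^2)$. On $|z|\le2R$, outside a set of area $o(R^2)$, the series is at most $R^C$, and $|\beta|\le R$ by the ergodic theorem. The mean value inequality therefore gives
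$$
\mathcal E(R)\le C\log R+o(1)\,\mathcal E(2R).
$$
By iteration $\mathcal E(R)=O(\log R)$, so $E$ is a polynomial.

Since $M(R)/R^l\to0$, there are radii $R_j\to\infty$ with $M(tR_j)\le t^lM(R_j)$ for all $t\ge1$. Put
$$
\nu_j=\frac1{M(R_j)}\sum_{|p|\le3R_j}c_p\delta_{p/R_j},\qquad
\beta_j(z)=\frac{R_j\beta(R_jz)}{M(R_j)}.
$$
On $|z|<2$ the function $\beta_j$ is the sum of the Cauchy transform of $\nu_j$, a uniformly bounded holomorphic function, and a polynomial of bounded degree. Along a subsequence $\nu_j\to\nu$, and the Cauchy transforms converge in $L^1$. Since $\beta_j\to0$ in measure, the polynomials stay bounded. So the Cauchy transform of $\nu$ is holomorphic on $|z|<2$, and $\nu=0$ there. On the other hand, by the ergodic theorem $\nu$ is positive on a nonnegative radial test function equal to $1$ on the unit disc. This is a contradiction. Q.E.D.

\head{Claim 1.} There are countably many irreducible proper subvarieties $V_1,V_2,\dots$ of $A\times\PP_1$ such that $I(\sigma)\le0$ for every stationary curve contained in none of them.

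\medskip
We distinguish three cases. Exceptions occur only in the third.

\head{Case I: $x$ satisfies no algebraic differential equation over $\C(B)$.}
We turn multiple contacts into passages through centres of blow-ups, in the spirit of Vojta [V00].

\medskip
Fix a typical sample and a large integer $L$. Cut the plane into squares of side $L$. In each square match the points of $S$ in pairs $(p,p')$, leaving at most one unmatched. Put
$$
\varphi_0(z)=\prod\frac{1-z/p}{1-z/p'}\,e^{z(1/p-1/p')}.
$$
On $|z|=R$ the logarithm of a factor with $|p|>3R$ is $O(R^2/|p|^3)$. For any other factor the absolute value of the logarithm of the modulus has mean $O(R/|p|^2+(\log R)/R)$. Hence $m(R,\varphi_0)=O(R\log R)$.

Take three differentially independent entire functions of order zero, for instance power series whose coefficients decrease rapidly and are algebraically independent over $\mathbf Q$. One of them, $h$, satisfies no differential equation over $\C(B)\langle x,\varphi_0\rangle$. Put $\varphi=h\varphi_0$. Then $x$ and $\varphi$ are differentially independent over $\C(B)$, and
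$$
2T(R,\varphi)\le (I([S])+o(1))\pi R^2/2.\leqno(5)
$$

Let $Y\to B\times\PP_1\times\PP_1$ be a birational morphism from a projective manifold on which the following finitely many rational functions become morphisms to $\PP_1$:
$$
e_q\varphi^{\pm j},\quad x^{-1}\varphi^{\pm j}\quad(1\le j\le L),\qquad
\big(\theta^{k\nu}e_{q-k}/e_q\big)^{q!}\quad(1\le k\le q,\ \nu\in\tfrac1{q!}\mathbf Z,\ |\nu|\le L).
$$
Here $\theta$ runs over local equations of $(\Delta\cap B)_{red}$ on a finite cover. Let $E$ be the Jacobian divisor of this morphism and $\gamma$ the lift of $(a,x,\varphi)$ to $Y$.

The map $Y\to B$ is smooth outside some reduced divisor $\Delta_1\subset B$. It is also smooth at every point of $\gamma$. Indeed, over a general point of $\Delta_1$ the image of its differential contains the tangent space of $\Delta_1$, by generic smoothness on strata. At a point of $\gamma$ it also contains $v$, and (2) applies.

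\medskip
We claim that
$$
T(R,\gamma,K_Y)\le o(R^2).\leqno(6)
$$
Apply (D) with $F=\varepsilon H-K_Y$, where $H$ is ample on $Y$ and $\varepsilon$ is rational. Let $Q$ be the resulting jet differential. Where $Y\to B$ is smooth, the jets lying over lines of velocity $v$ form a submanifold $J$. It is cut out by the independent global functions $b'-v,b'',b''',\dots$, with $b$ the linear coordinates of $B$. Expand $Q$ in these functions, and let $Q_0$ be a nonzero coefficient of the term of lowest degree. It is a well defined regular function on $J$ with values in the same multiple of $F$.

Its pullback by $\gamma$ is holomorphic, and it is nonzero by differential independence. After multiplication by a power of an equation of $\Delta_1$, the function $Q_0$ is the restriction of a polynomial in the jets locally on all of $Y$. Now $m(R,a,\Delta_1)=o(R^2)$ by Lemma 1, and $T(R,\gamma,H)=O(R^2)$. So Jensen's formula and the logarithmic derivative lemma give $T(R,\gamma,F)\ge-o(R^2)$. As $\varepsilon$ is arbitrary, (6) follows.

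\medskip
Next let $p$ satisfy $|n_p|<L$ and $h(p)\ne0$, and suppose that $p$ is matched if it lies in $S$. We claim that
$$
\ord_p\gamma^*E\ge n_p+2\max(0,-\ord_px)+1_S(p).\leqno(7)
$$
Outside $S\cup a^{-1}\Delta$ the right side is zero.

If $p\in S$ has multiplicity $j$, the right side is $j$. Local coordinates downstairs are $b$, then $y=e_q$ or $1/x$, and $y_1=\varphi$ or $1/\varphi$, with $\ord_py=j$ and $\ord_py_1=1$. The function $y/y_1^j$ is regular at $\gamma(p)$. Since $dy\wedge dy_1=y_1^j\,d(y/y_1^j)\wedge dy_1$, we get (7).

If $a(p)\in\Delta$, adjoin $\theta^{1/q!}$. Since $Y\to B$ is smooth at $\gamma(p)$, we still have a manifold, on which the $\alpha_i$ are meromorphic. The functions $\theta^{n_p}/(x-\alpha_i)$ are holomorphic near $\gamma(p)$, because their symmetric functions are bounded there. One of them is a unit. So the fibrewise differential of $x$ is divisible by $\theta^{n_p}$. This gives (7); at a pole one uses the coordinate $1/x$, which brings the factor $x^{-2}$.

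\medskip
The right side of (7) is integrable, so the excluded points contribute an intensity tending to $0$ as $L\to\infty$. By (6),
$$
N(R,\gamma,E)\le2T(R,x)+2T(R,\varphi)+o(R^2).
$$
With (3), (5) and (7) this yields $I(\sigma)+2\deg x+I([S])\le2\deg x+I([S])$, as required.

\head{Case II: $x$ is transcendental over $\C(B)$ and satisfies a differential equation.}
Let $P(x,x',\dots,x^{(d)})=0$ be an irreducible equation of least order $d\ge1$ over $\C(B)$. Put $P_i=\partial P/\partial x^{(i)}$. The linearized operator $\mathcal L=\sum P_i\,(d/dz)^i$ has order $d$. Its {\it exponents} at a point are the roots of its indicial polynomial.

\head{Claim 2.} There is $\eta>0$ such that the points $p$ at which fewer than $d$ integers of $[n_p,\Lambda]$ are exponents have intensity $O(\Lambda^{-\eta})$.

\medskip
This settles Case II. Indeed, almost surely every point then has $d$ distinct integer exponents, all at least $n_p$. The indicial polynomial has degree $d$, so $\beta=-P_{d-1}/P_d$ has only simple poles. Its residue at $p$ is the sum of the exponents minus $d(d-1)/2$, which is at least $dn_p$. Claim 2 also gives the moment condition of Lemma 2, with any exponent less than $\eta$. By that lemma and (3) we obtain $d\,I(\sigma)\le0$.

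\medskip\noindent
{\it Proof of Claim 2.} Cover $B$ by finitely many affine open sets on which $\Delta$ has an equation, and fix one of them, $B_0$. Its coordinate ring is stable under differentiation along $v$. We treat the points where $x$ is finite. The poles are treated in the same way with $1/x$ as the unknown, which shifts the exponents and their lower bound by the same number $-2\ord_px$.

Put $N=\dim B+d$, and clear the denominators of $P$. Let $\mathcal F$ be the finite set consisting of the nonzero $P_i$, the equation of $\Delta$, and numerators and denominators of the $e_k$. The {\it type} of $p$ is $\tau=(\ord_pF)_{F\in\mathcal F}$, and its {\it size} is $s=\sum\tau_F$. The type determines $n_p$. If $s=0$, then $n_p=0$ and the exponents are $0,\dots,d-1$. Points of size greater than $s$ have intensity $O(1/s)$. It suffices to prove the following for a suitable integer $C_1$ and all large $k$, where $K=k^{C_1}$.

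\medskip\noindent
$(*)$ Consider the points of size $1\le s\le k/10$ which have fewer than $d$ integer exponents in $[n_p,k]$ and none in $(k,K]$. They have intensity $O(K^{-1/2N})$.

\medskip\noindent
Indeed, put $k_{i+1}=k_i^{C_1}$, with $k_0$ as large as possible subject to $k_{d+1}\le\Lambda$. At every point one of the $d+1$ intervals $(k_i,k_{i+1}]$ contains no exponent.

\medskip
We first show that the $k$-jets of the points in $(*)$ lie in a variety of dimension at most $N-2$. Let $t=z-p$ and $x=\sum x_jt^j$. Let $Y_{2k}\subset B_0\times\C^{2k+1}$ be the Zariski closure of the $2k$-jets of the curve. It is the closure of the image of $\{P=0\}$ under a rational map of degree $O(k)$, with common denominator a power of $P_d$. So it has dimension $N$ and degree at most $k^C$.

The jets of type $\tau$ form an open subset of a subvariety of $Y_{2k}$ cut out by equations of degree $O(k)$. By B\'ezout's inequality in dimension $N$, the degrees of its components have sum at most $k^C$. There are at most $k^C$ types. On jets of type $\tau$ we have
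$$
\mathcal Lt^j=\mathcal I(j)\,t^{j+\delta}+\cdots,\qquad \delta=\min_i(\tau_{P_i}-i)\le s.
$$
The indicial polynomial $\mathcal I(j)$ is a polynomial of degree $O(k)$ in the $k$-jet.

Take a component containing the jet of a point in $(*)$, and let $W$ be the closure of its projection to $k$-jets. At a general point of the component, fewer than $d$ integers of $[n_p,k]$ are roots of $\mathcal I$. A tangent vector $(\dot b,\dot x)$ at that point satisfies
$$
\dot P=O(t^{2k-d}),\qquad \dot F=O(t^{\tau_F})\quad(F\in\mathcal F).
$$
The translation vector $(v,x')$ satisfies the first condition. It violates the second, by exactly one order, for each $F$ with $\tau_F>0$. So the tangent vectors and the translation vector span a space of $k$-jets of dimension $\dim W+1$.

Consider the combinations of the form $(0,\xi)$. Their $k$-jets form a space of dimension at least $\dim W+1-\dim B$. If $\ord\xi=j\le k$, then $\mathcal I(j)=0$. Moreover $j\ge n_p$. This is trivial outside $S\cup a^{-1}\Delta$, and on $S$ it is (4) with $\iota=1$. Over $\Delta$ the translation vector cannot occur in the combination, as one sees by taking for $F$ the equation of $\Delta$, so (4) applies with $\iota=0$. Thus $j$ takes at most $d-1$ values, and
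$$
\dim W\le N-2.
$$

Next we express $x_j$ for $k<j\le K$ through the $k$-jet, by the recursion of Hurwitz [H89]. Expand $P$ around the $k$-jet of $x$ and take the coefficient of $t^{j+\delta}$. We obtain
$$
\mathcal I(j)\,x_j=\sum c_{j_1\dots j_\nu}\,x_{j_1}\cdots x_{j_\nu},\qquad j_l>k.
$$
Here $j_1<j$ if $\nu=1$, and $\sum(j_l-d)\le j+\delta$ in every term. Give $x_j$ the weight $w(j)=j-s-2d-1\ge j/2$. In every term the difference $g=w(j)-\sum w(j_l)$ is at least $1$. The coefficient of the term is a linear combination of Taylor coefficients, of order at most $g+O(k)$, of fixed differential polynomials. So it is a polynomial of degree $O(kg)$ in $(b,x_0,\dots,x_k)$. Put
$$
D_w=\prod_{k<i\le K}\mathcal I(i)^{\lfloor w/w(i)\rfloor}.
$$
This product has $O(w\log K)$ factors, and $\mathcal I(j)\prod_l D_{w(j_l)}$ divides $D_{w(j)}$. By induction, a monomial of weight at most $w$ equals a polynomial of degree $O(kw\log K)$ in the $k$-jet, divided by $D_w$. The denominator is nonzero at the points in $(*)$.

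Now let $Q$ be a polynomial of degree at most $m\le K$ in $N$ algebraically independent functions, namely $\dim B$ coordinates of $B_0$ and $x,\dots,x^{(d-1)}$. Each of its first $K-d$ Taylor coefficients, multiplied by $D_K$, is a polynomial of degree $O(kK\log K)$ in the $k$-jet, depending linearly on $Q$. We require all these polynomials to vanish on all the varieties $W$. The Hilbert function of $W$ in degree $e$ is at most $\deg W\binom{e+\dim W}{\dim W}$ [C89]. So the number of conditions is at most
$$
k^CK(K\log K)^{N-2}.
$$
Take $m=\lfloor K^{1-1/2N}\rfloor$. The number of unknowns is of order $K^{N-1/2}$, which is larger when $C_1$ is large. We obtain a nonzero stationary function of degree $O(m)$ which vanishes to order at least $K-d$ at all points in $(*)$. Their intensity is therefore $O(m/K)$. This proves $(*)$ and Claim 2. Q.E.D.

\head{Case III: $x$ is algebraic over $\C(B)$.}
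The Zariski closure $V$ of the curve is then generically finite over $B$. Call $V$ {\it bad} if it arises from a stationary curve with $I(\sigma)>0$. Fix the degree of $V$ and the abelian subvariety $A'$ of which $B$ is a translate; there are countably many choices. Let $\Sigma$ be a component of the Zariski closure of the set of these bad $V$ in the Chow variety. It suffices to show that $\Sigma\to A/A'$ is generically finite, for then the members of $\Sigma$ sweep out a variety of dimension at most $\dim A$.

If it is not, a general bad $V\in\Sigma$ moves over the same $B$ in a family $x(b,s)$. The derivative $\xi=\partial x/\partial s$ is a nonzero rational function on $V$. By generic smoothness, outside a subset of codimension two of $B$, the branch locus, $\Delta$ and the zeros and poles of the $e_k$ form a smooth divisor which moves smoothly with $s$. By (2) the line crosses this divisor transversally. Since $x$ is single valued on the line, its branch $x(b,s)$ is meromorphic near each crossing.

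Hence $\partial_s\log e_k$ has at most a simple pole at a crossing. It has none over $\Delta$, which does not move. By (4) we get $\ord_p\xi\ge n_p$ on $S\cup a^{-1}\Delta$, and elsewhere $\xi$ is holomorphic. The divisor of $\xi$ has intensity zero, so $I(\sigma)\le0$ by (3). This contradiction completes the verification of Claim 1.

\head{A Covering Lemma.}
Return to an arbitrary curve $(a,x)$ on a disc. The points $\alpha_1,\dots,\alpha_q,\infty$ define a multivalued map to $\mathcal M=\overline M_{0,q+1}$. Together with $x$ they define a map to the universal curve $\mathcal U=\overline M_{0,q+2}$. Both spaces are embedded in products of projective lines by the cross-ratios. Let $\omega_0$ and $\omega$ be the resulting K\"ahler forms. They are symmetric in the $\alpha_i$, so they define measures on the disc. Write $\len$ for length with respect to $\omega$, and put $\mu=\omega_0+[a^{-1}\Delta]$.

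The map $[(x-\alpha_i)^{-1}]$ is a morphism on $\mathcal U$ [K93], so $\kappa$ comes from a smooth closed form there. This form has degree $k-2$ on a component of a fibre with $k$ special points, and it vanishes on the marked sections.

The next lemma is a local version of the argument of [Y04b]. We present Ahlfors' method [A35] by means of graphs, following Duval [Du14].

\head{Lemma 3.} There is a constant $C$, depending only on $q$, such that for every closed disc $R$ whose boundary misses $a^{-1}\Delta$,
$$
\sigma(R)\le C\Big(\mu(R)+\sqrt{\mu(R)\,\omega(R)}+\len\partial R\Big).\leqno(8)
$$
If the image of $R$ in $\mathcal M/\mathfrak S_q$ has sufficiently small diameter, then
$$
\kappa(R)\le\big(\#(R\cap(S\cup a^{-1}\Delta))-1\big)^++C\len\partial R.\leqno(9)
$$

\noindent
{\it Proof.} Consider a fibre of $\mathcal U\to\mathcal M$. For each component $c$, with $k_c$ special points, choose a cross-ratio $u_c$ of $x$ with three marked points which is an isomorphism on $c$ and constant on the other components. Near the fibre, $\kappa-\sum_c(k_c-2)u_c^*\omega_{FS}$ is the differential of a bounded form. Choose a graph $\Theta_c\subset\PP_1$, with two vertices joined by $k_c$ edges, each of whose faces contains one special point. Near the fibre the sets $u_c^{-1}\Theta_c$ are disjoint, even after small rotations of the graphs. Finitely many such neighbourhoods of fibres cover $\mathcal U$.

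Let $\tilde R\to R$ be the connected Galois cover, of degree $e$, on which the targets become single valued. Let $R'\subset\tilde R$ be a domain mapped into one of these neighbourhoods. Let $\mathcal G_c$ be the union of all complete lifts to $R'$ of edges of $\Theta_c$. An incomplete lift ends on $\partial R'$. We average over small rotations of $\Theta_c$. By Crofton's formula the mean number of incomplete lifts is $O(\len\partial R')$. By Ahlfors' first covering theorem the mean number of preimages of a vertex is $\int_{R'}u_c^*\omega_{FS}+O(\len\partial R')$. So for suitable rotations Stokes' formula gives
$$
\kappa(R')\le-\sum_c\chi(\mathcal G_c)+C\len\partial R'.\leqno(10)
$$

Suppose that a disc in $R'$ has its boundary in $\mathcal G_c$. Its image under $u_c$ covers a face of $\Theta_c$. The $u_c$-coordinate of some marked point stays inside this face. By Rouch\'e's theorem the disc contains a point over $S\cup a^{-1}\Delta$.

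For a nonempty graph $\mathcal G$ in the interior of $\tilde R$ we have
$$
-\chi(\mathcal G)\le\#\{\hbox{interior faces that are discs}\}-\chi(\tilde R).\leqno(11)
$$
Removing from $\tilde R$ the points over $S\cup a^{-1}\Delta$ leaves a surface of Euler characteristic $e\,(1-\#(R\cap(S\cup a^{-1}\Delta)))$. So (10) with $R'=\tilde R$ and (11) give (9).

For (8), cut $\tilde R$ along the preimages of a fine net of great circles under all the cross-ratios of $\mathcal M$. Each piece is mapped into one of our neighbourhoods. By averaging over rotations of the nets, we may assume that the cuts have length $O(\sqrt{\omega_0(R)\omega(R)})$ and that $O(\omega_0(R))$ of them are closed curves. Add (10) over the pieces and apply (11) to the union of all the graphs. A face which is a disc either lies in a piece or contains a closed cut. This proves (8). Q.E.D.

\medskip
Fix a smooth radial decreasing function $\psi$ of integral $1$ supported in the unit disc, and a test function $\tilde\psi\ge0$ equal to $1$ on that disc. Integrating (8) over the radius and using the Cauchy--Schwarz inequality, we get
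$$
\langle\sigma,\psi\rangle\le\varepsilon\langle\omega,\tilde\psi\rangle+C_\varepsilon\big(1+\langle\mu,\tilde\psi\rangle\big).\leqno(12)
$$
The same constants serve for all dilates of $\psi$ and $\tilde\psi$.

\head{Proof of Theorem B.}
Suppose that the theorem fails. By Borel's lemma there is a sequence of radii $r=e^t\to\infty$ along which, with $T=T(r)$ and $s=T^{-1/8}$,
$$
\sigma[r]\ge\varepsilon_0T,\qquad T(re^{2\sqrt s})\le2T,
$$
where $\varepsilon_0>0$. Since $a$ is nonconstant, $r^2=O(T)$. Every positive measure $\nu$ used below satisfies $\nu[\,\cdot\,]=O(T(\,\cdot\,))$. It therefore has mass $O(T/\sqrt s)$ on $|z|\le re^{\sqrt s}$.

\medskip
{\it The rescaling.} Write $z=e^w$ with $w\in\C/2\pi i\mathbf Z$, and let $d\lambda$ be Lebesgue measure. Let $G=t-\operatorname{Re}w$ on the strip $0\le\operatorname{Re}w\le t$, and $G=0$ elsewhere. Let $\rho=|da/dw|$ in a flat metric. Let $k_s$ be the probability density proportional to $\exp(-\operatorname{dist}(w,0)/s)$. Define $\ell(w)$ by
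$$
\ell^{-2}=T/t^2+k_s*\big(\rho^2\,1_{\{-1\le\operatorname{Re}w\le t+\sqrt s\}}\big).
$$
Then $\ell\le s^2$ and $|\nabla\log\ell|\le1/s$. The total mass $\tilde T$ of $G\ell^{-2}d\lambda$ is comparable to $T$.

Choose $w$ at random with law $G\ell^{-2}d\lambda/\tilde T$. Pull everything back by $\zeta\mapsto w+\ell(w)\zeta$, and mark the result with an index $w$. On compact sets $\ell(w+\ell(w)\zeta)/\ell(w)=1+O(s)$. By the mean value and Cauchy inequalities, $a_w'=O(1)$ and $a_w''=O(s)$ there. The function $G$ is $1$-Lipschitz except at $\operatorname{Re}w=0$, which contributes an error $O(t)$. So Fubini's theorem gives, for every test function $\phi$,
$$
\mathbf E\langle\nu_w,\phi\rangle=\frac{\nu[r]}{\tilde T}\int\phi+o(1).\leqno(13)
$$
Along a subsequence put $\bar\nu=\lim\nu[r]/\tilde T$. We have $\bar\sigma>0$.

By (13) the laws of the random measures $\nu_w$ are tight. This applies in particular to the spherical area of $x_w$. Meromorphic functions with locally bounded area subconverge locally uniformly off a discrete set. So, with local convergence in measure for $x_w$, the joint law of $a_w$, $x_w$ and any finite list of these measures subconverges. By Skorokhod's theorem we may assume almost sure convergence.

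The limit consists of a map $b+\zeta v$, a function $x_\infty$ which is meromorphic or identically $\infty$, and measures $\nu_\infty$ with $I(\nu_\infty)\le\bar\nu$. The area of $x_\infty$ has finite intensity. The limit is stationary, because the map $w\mapsto w+\ell(w)\zeta$ has derivative within $O(s)$ of the identity and changes the law of $w$ by $o(1)$. The velocity $v$ is random and may vanish.

\medskip
{\it The limit lines.} For every proper subvariety $Z\subset A$,
$$
\hbox{the event }\{v\ne0,\ b\in Z\}\hbox{ has probability zero.}\leqno(14)
$$
Suppose first that $A$ is simple. If (14) failed, stationarity would give a line meeting $Z$ in a set of positive area, and hence lying in $Z$. But every line is Zariski dense.

Suppose next that $a$ has finite order. Then it lifts to a polynomial map. The law of $b$, weighted by $|v|^2$, is the limit of $a_*(G\rho^2d\lambda)/\tilde T$. By Weyl's equidistribution theorem it is a multiple of the Haar measure on a translate of a connected real subtorus containing $a(\C)$. This translate does not lie in $Z$, so $Z$ has measure zero in it. Thus (14) holds in both cases.

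For any system of targets, let $Z\subset A$ have codimension at least two and contain the singular locus of $\Delta$ and the indeterminacy loci of the cross-ratios. There are countably many abelian subvarieties. A general translate of each meets $Z$ in codimension at least two and cuts a reduced divisor on $\Delta$. So by (14) and (2), almost every limit line with $v\ne0$ misses $Z$ and is transversal to $\Delta$.

It follows that $\mu$ loses no mass:
$$
\bar\mu=I(\mu_\infty),\qquad \mu_\infty=0\ \hbox{ on }\{v=0\}.\leqno(15)
$$
To see this, let $\Pi$ be the sum of the polar divisors of the cross-ratios $\chi_j$ of $\mathcal M$, viewed as a $\mathbf Q$-divisor on $A$. The function $U=\sum\frac12\log(1+|\chi_j|^2)+\log\|\theta_\Pi\|$, with $\theta_\Pi$ the canonical section, is continuous and quasi-plurisubharmonic off $Z$. Hence it is bounded above. Jensen's formula gives $\mu[r]\le T(r,a,\Pi+\Delta)+O(1)$.

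Since $a_w'$ is bounded, (13) shows that $\bar\mu$ is at most the intensity of $c_1(\Pi+\Delta)$ on the limit lines. Apply Lemma 1 to $C-U$ and to $C-\log\|\theta_\Delta\|$, and use transversality. This intensity then equals that of the measure $\mu$ of the lines with $v\ne0$, which is at most the intensity of $\mu_\infty$ on $\{v\ne0\}$. Since $I(\mu_\infty)\le\bar\mu$, we get (15).

\medskip
{\it Points of concentration.} On $\{v\ne0\}$ we claim that
$$
\sigma_\infty\le
\begin{cases}
0&\hbox{if $x_\infty$ is identically a target or $\infty$,}\\
\sigma(b+\zeta v,x_\infty)&\hbox{otherwise.}
\end{cases}\leqno(16)
$$
Off a discrete set the maps to $\mathcal U$ converge locally uniformly, and so does $\kappa$. Thus only atoms need attention. Take a small disc $R$ around a point $p$. Far along the sequence it contains at most one point of $a_w^{-1}\Delta$, and its image in $\mathcal M/\mathfrak S_q$ is small. The limiting length of $\partial R$ tends to $0$ with the radius. So (9) gives $\sigma_\infty(\{p\})\le0$.

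If $p$ belongs to the set $S$ of the limit curve, then $R$ contains no point of $a_w^{-1}\Delta$. By the argument principle it contains a point of $S_w$. Now (9) gives $\sigma_\infty(\{p\})\le-1$. This proves (16).

\medskip
{\it Adding targets.} Fix $i_0$. Add to the targets those $V_i$ of Claim 1, with $i\le i_0$, which dominate $A$ and differ from $\{x=\infty\}$. Enlarge $\Delta$ accordingly, and mark the new objects with a star. Put
$$
u=\tfrac12\log\frac{\sum^*|x-\alpha|^{-2}}{\sum|x-\alpha|^{-2}}\ge0,\qquad
\hat\sigma=\sigma+dd^cu.
$$
By Jensen's formula $\sigma[r]\le\hat\sigma[r]+O(1)$. Also $dd^cu$ equals $\kappa^*-\kappa$ minus a positive atomic measure, which has mass at least $1$ at each point of $S^*\setminus S$. Hence $\hat\sigma\le\sigma^*$. We pass to a further subsequence so that the new measures converge too. This does not change the law of the limit curve.

Apply (12) to the starred system. By (15) the variables $\langle\mu_w^*,\tilde\psi\rangle$ converge in $L^1$. So Fatou's lemma and (13), followed by $\varepsilon\to0$, give
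$$
\bar\sigma\le I(\hat\sigma_\infty).
$$
We estimate the right side on three invariant events.

On $\{v=0\}$ we have $\mu^*_\infty=0$. Then (12), used for larger and larger dilates, shows that the intensity is at most $0$.

If $v\neq0$ and $x_\infty$ is identically $\infty$ or a starred target, then $\hat\sigma_\infty\le\sigma_\infty^*\le0$ by (16).

On the remaining event the functions $u_w\ge0$ converge in measure to the function $u$ of the limit curve. Their Laplacians have locally bounded mass, so they converge in $L^1_{loc}$. By Lemma 1 the measures $\hat\sigma_\infty$ and $\sigma_\infty$ have the same intensity on this event. By (16) and Claim 1, an ergodic component contributes positively only if it lies in some $V_i$. By (14) we may assume that $V_i$ dominates $A$, and then $i>i_0$.

So $\bar\sigma$ is at most the intensity of $\kappa_\infty$ on the event that the first dominant $V_i$ containing the limit curve has $i>i_0$. This tends to $0$ as $i_0\to\infty$, which contradicts $\bar\sigma>0$. Q.E.D.

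\head{Final Step in the Proof of Theorem A.}
Choose $x\in\C(X)$ transcendental over $\C(A)$, and let $a=\pi\circ f$. Then $(a,x\circ f)$ is Zariski dense in $A\times\PP_1$, and $T(r)=O(T(r,f,H))$.

Cover $X$ by finitely many relatively compact charts with rational coordinates $u_1,\dots,u_n$, in each of which $D$ is defined by a product of some of the $u_j$. For a system of targets, call the union of the targets, $\{x=\infty\}$ and $\Delta\times\PP_1$ the boundary. Choose the system so large that, off the boundary, $(\pi,x)$ is a finite \'etale cover on which all the $u_j$ are units. Let $\Omega$ be an invariant volume form on $A$, and put
$$
F=\frac{\|\theta_\Delta\|\,\big(\sum|x-\alpha_i|^{-2}\big)^{-1/2}}{\|\Omega\wedge dx\|_{K_X+D}},
$$
with metrics of Fubini--Study type.

Outside a subvariety $Z\subset A$ of codimension at least two, $\Delta$ is smooth and each $\alpha_i-\alpha_j$ is a unit times a fractional power of $\theta_\Delta$. After we adjoin a root $\tau$ of $\theta_\Delta$ locally, the family of stable marked curves is toroidal, with equations $yy'=\tau^k$ at the nodes. The determinant of its logarithmic cotangent bundle is generated by the forms $\theta_\Delta^{-1}\Omega\wedge dx/(x-\alpha_i)$. So $F$ is comparable to the norm, in this determinant, of a local generator of $K_X+D$.

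By Abhyankar's lemma each $u_j$ is locally a unit times a fractional monomial on the toroidal model. Hence $du_j/u_j$ is bounded as a logarithmic form, and so is $du_j$ over its chart. It follows that $F$ is bounded over compact subsets of $A\setminus Z$. Since $F$ is semialgebraic, the \L ojasiewicz inequality gives
$$
F\le C\operatorname{dist}(\pi(\cdot),Z)^{-C}.\leqno(17)
$$

Let $p\in S\cup a^{-1}\Delta$ with $a(p)\notin Z$ and $f(p)\notin D$. On the toroidal model the logarithmic norm of $(z-p)\,\partial/\partial z$ is bounded below, while all the bounded forms $du_j$ take values $O(z-p)$ on this vector. So $F\circ f$ vanishes to order at least $1$ at $p$.

Apply Jensen's formula to $\log F\circ f$. With (17) it gives
$$
\begin{aligned}
T(r,f,K_X+D)-N_1(r,f,D)\le{}&\sigma[r]+T(r,a,\Delta)-N_1(r,a,\Delta)\\
&+C\big(m(r,a,Z)+N(r,a,Z)\big)+O(1).
\end{aligned}
$$
Theorem B and (Y) now yield (1). Q.E.D.

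\head{Remark.} The hypothesis that $A$ be simple or $a$ of finite order enters only through (14). So both theorems hold for any $A$, provided that no limit of the normalized Nevanlinna area measures of $a$ charges a proper subvariety. A curve of infinite order in a nonsimple abelian variety can concentrate its area along a special translate of an abelian subvariety. We have not proved (1) in that case.

\head{References.}

\medskip\noindent
[A35] L. Ahlfors, Zur Theorie der \"Uberlagerungsfl\"achen, Acta Math. 65 (1935), 157--194.

\medskip\noindent
[C89] M. Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, Bull. Soc. Math. France 117 (1989), 305--318.

\medskip\noindent
[De11] J.-P. Demailly, Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture, Pure Appl. Math. Q. 7 (2011), 1165--1207.

\medskip\noindent
[Du14] J. Duval, Sur la th\'eorie d'Ahlfors des surfaces, Enseign. Math. 60 (2014), 417--420.

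\medskip\noindent
[G72] P. Griffiths, Holomorphic mappings: survey of some results and discussion of open problems, Bull. Amer. Math. Soc. 78 (1972), 374--382.

\medskip\noindent
[GHX26a] B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.

\medskip\noindent
[GHX26b] B. Guo, L. Hou and S.-Y. Xie, A sharp second main theorem for entire curves on surfaces, arXiv:2612.40979.

\medskip\noindent
[H89] A. Hurwitz, Sur le d\'eveloppement des fonctions satisfaisant \`a une \'equation diff\'erentielle alg\'ebrique, Ann. Sci. \'Ecole Norm. Sup. 6 (1889), 327--332.

\medskip\noindent
[K93] M. Kapranov, Veronese curves and Grothendieck--Knudsen moduli space $\overline M_{0,n}$, J. Algebraic Geom. 2 (1993), 239--262.

\medskip\noindent
[M98] M. McQuillan, Diophantine approximations and foliations, Publ. Math. IH\'ES 87 (1998), 121--174.

\medskip\noindent
[NW14] J. Noguchi and J. Winkelmann, Nevanlinna Theory in Several Complex Variables and Diophantine Approximation, Springer, 2014.

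\medskip\noindent
[NWY02] J. Noguchi, J. Winkelmann and K. Yamanoi, The second main theorem for holomorphic curves into semi-abelian varieties, Acta Math. 188 (2002), 129--161.

\medskip\noindent
[NWY08] J. Noguchi, J. Winkelmann and K. Yamanoi, The second main theorem for holomorphic curves into semi-abelian varieties II, Forum Math. 20 (2008), 469--503.

\medskip\noindent
[SY97] Y.-T. Siu and S.-K. Yeung, Defects for ample divisors of abelian varieties, Schwarz lemma, and hyperbolic hypersurfaces of low degrees, Amer. J. Math. 119 (1997), 1139--1172.

\medskip\noindent
[SY03] Y.-T. Siu and S.-K. Yeung, Addendum to [SY97], Amer. J. Math. 125 (2003), 441--448.

\medskip\noindent
[V00] P. Vojta, On the $abc$ conjecture and Diophantine approximation by rational points, Amer. J. Math. 122 (2000), 843--872.

\medskip\noindent
[Y04a] K. Yamanoi, Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties, Forum Math. 16 (2004), 749--788.

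\medskip\noindent
[Y04b] K. Yamanoi, The second main theorem for small functions and related problems, Acta Math. 192 (2004), 225--294.

\end{document}
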